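# Hybrid numerical-asymptotic approximation for high frequency scattering by nonconvex polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hybrid numerical-asymptotic (HNA) boundary element methods approximate a scattered wave by prescribed oscillatory functions multiplied by piecewise polynomials. We prove that such approximations are effective for every nontrapping polyhedron in three dimensions, sound-soft or sound-hard. This class contains all star-shaped polyhedra. For each $m$ there are finitely many piecewise algebraic phases and finitely many curvilinear boundary patches, all independent of the wavenumber $k$, such that the associated $hp$ space achieves error $O(k^{-m})$ with $O(\log^4k)$ degrees of freedom, uniformly in the incident direction. All shadow boundary effects are resolved by mesh refinement. The analysis rests on a piecewise analytic description of finite-time wave propagation in an arbitrary polyhedron, and on a decay estimate for multiply diffracted waves.

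## 1 Introduction

Time-harmonic acoustic scattering is governed by the Helmholtz equation
$$(\Delta+k^2)u=0,\qquad k>0.\tag{1.1}$$
A boundary element method (BEM) based on piecewise polynomials must resolve the wavelength, so in three dimensions it needs of the order of $k^2$ degrees of freedom. The HNA approach, surveyed in [5], instead approximates the unknown boundary data by a sum $\sum_j e^{ikS_j}a_j$. The phases $S_j$ are fixed in advance and only the amplitudes $a_j$ are discretised.

For convex polygons [7, 16] and for a class of nonconvex polygons [6], $O(\log^2k)$ degrees of freedom are known to suffice for any fixed accuracy. In three dimensions there are methods for smooth convex bodies [13] and numerical studies of screens [5, §7.6], [14]. We know of no rigorous HNA estimate for a nonconvex obstacle in three dimensions. Spaces of coherent states [8] apply to general smooth media, but their dimension grows like a power of $k$.

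There are two difficulties. The first is the rapid variation of the amplitudes near shadow boundaries. Hewett [15] showed that, for the polygons of [6], mesh grading can replace the canonical diffraction solution there. He proposed this as a general principle, also in three dimensions. His proof uses explicit properties of the Fresnel integral, and no comparable formula covers polyhedral vertices or the overlapping shadow boundaries of multiply diffracted waves. The second difficulty is that repeated diffraction by edges generally produces infinitely many phases.

In this paper we overcome both difficulties for all nontrapping polyhedra. Our main result, Theorem 2.5, gives HNA spaces of dimension $O(p^4)$ with best approximation error at most
$$C\big(k^Ae^{-\tau p}+(k+p)^{-m}\big),$$
where $m$ can be prescribed arbitrarily.

The proof has two ingredients. Theorem 3.1 shows that, for a finite time, a wave in any polyhedron can be approximated exponentially well by analytic functions on finitely many semialgebraic cells. It combines the Cheeger–Taylor calculus on cones [9] with the preparation theorem of real analytic geometry [17, 19, 20]. Related uses of cell decompositions to parametrise sets and to integrate functions appear in [2, 10, 11, 24].

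Theorem 4.1 shows that, for a nontrapping polyhedron, a finite time suffices to reach accuracy $O(k^{-m})$. It is a three-dimensional counterpart of the very weak Huygens principle of Baskin and Wunsch [1] for polygons, and needs no general position assumption. Melrose, Vasy and Wunsch [18] proved a gain of regularity for a single diffraction at a corner. We obtain a cumulative gain by counting rays with the gluing construction of Burago, Ferleger and Kononenko [4].

In §2 we state the problem and the main results. Theorems 3.1 and 4.1 are proved in §3 and §4, and are combined in §5.

## 2 Scattering by a nontrapping polyhedron

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz polyhedron with boundary $\Gamma$ and connected exterior $D$. Let $\mathbf n$ be the unit normal pointing into $D$. The total field $u=u^i+u^s$ solves (1.1) in $D$, where $u^i=e^{ik\mathbf d\cdot x}$, $|\mathbf d|=1$, and $u^s$ is outgoing. On $\Gamma$ either $u=0$ (sound-soft) or $\partial u/\partial\mathbf n=0$ (sound-hard). Throughout, $k\ge k_0>0$, and $C,c$ denote positive constants independent of $k$ and $\mathbf d$.

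### 2.1 Boundary integral equation formulation

By Green's formula, $u$ is determined by
$$\phi=\partial u/\partial\mathbf n\ \text{ (sound-soft)},\qquad \phi=u|_\Gamma\ \text{ (sound-hard)},$$
which solves a boundary integral equation in $L^2(\Gamma)$ [5, §2]. Suppose that $\Omega$ is sound-soft and $x\cdot\mathbf n\ge c$ on $\Gamma$. Then the star-combined operator of [21] is coercive uniformly in $k$, and its norm grows at most algebraically. Its Galerkin solution $\phi_N$ in any finite-dimensional space $V_N$ therefore satisfies
$$\|\phi-\phi_N\|_{L^2(\Gamma)}\le Ck^{C}\inf_{v\in V_N}\|\phi-v\|_{L^2(\Gamma)}.\tag{2.1}$$

### 2.2 High frequency solution behaviour

Let $M$ be the space obtained by gluing two copies of $\overline D$ along $\Gamma$. It is flat away from the union $\Sigma$ of the closed edges. Sound-soft and sound-hard solutions become odd and even functions on $M$. We write $B_R$ for the part of $M$ over $\{|x|<R\}$.

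Near each point, $M$ is a flat cone over its *link*, the space of directions at that point. The link is a compact surface of curvature one with finitely many cone points. Near each of its own points, such a surface is a spherical cone over a circle, which we also call a link.

**Definition 2.1.** A *geometric ray* on a circle is a unit-speed geodesic. A geometric ray in $M$, or in a two-dimensional link, is a unit-speed path made of finitely many geodesic segments (which may run along edges) with the following property. At every interior time, its backward and forward directions are joined by a geometric ray of length $\pi$ in the link of the current point. We call $\Omega$ *nontrapping* if, for each $R$, there is $T_0$ such that no geometric ray of length $T_0$ has both ends in $B_R$.

This is the three-dimensional form of the nontrapping condition in [1]. Diffracted rays are not required to escape.

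**Lemma 2.2.** *If $x\cdot\mathbf n\ge0$ on $\Gamma$, then $\Omega$ is nontrapping.*

*Proof.* Project a geometric ray $\gamma$ to $\overline D$. We claim that each jump of its velocity is a nonnegative combination of the normals of the faces at that point. This is clear on a circle, where the jumps are reflections. In general, let $\omega(s)$, $0\le s\le\pi$, be the projected ray in the link. The jump equals
$$\omega(0)+\omega(\pi)=\int_0^\pi(\omega''+\omega)\sin s\,ds,$$
and $\omega''+\omega$ consists of the velocity jumps of $\omega$. The claim follows by induction on dimension. Hence $(\gamma\cdot\gamma')'\ge1$, and a ray with both ends in $B_R$ has length at most $2R$. ∎

We next describe the amplitudes. Semialgebraic sets and functions below may depend semialgebraically on $\mathbf d$. A *cell* in $\mathbb R^n$ is a bounded set
$$\{\alpha_i(x_1,\dots,x_{i-1})<x_i<\beta_i(x_1,\dots,x_{i-1}),\ 1\le i\le n\}$$
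with continuous semialgebraic $\alpha_i<\beta_i$. It has coordinates
$$X_i=\frac{x_i-\alpha_i}{\beta_i-\alpha_i}\in(0,1),\qquad s_i=\log\frac{X_i}{1-X_i}\in\mathbb R .$$
A *tube* is a set $\{s\in\mathbb C^n:|\operatorname{Im}s_i|<c\}$. An *atlas* of a set is a finite family of disjoint cells covering it up to a null set. Surfaces are treated piece by piece in semialgebraic coordinates.

**Definition 2.3.** A family of functions $(f_q)_{q\ge1}$ is *admissible* if, on each cell of a fixed atlas, $f_q$ extends holomorphically to a fixed tube with $|f_q|\le Ce^{Cq}$. A function $f$ is *tame* if $\|f-f_q\|_{L^2}\le Ce^{-q}$ for some admissible family.

Replacing $q$ by a multiple shows that any exponential rate gives the same notion. These properties hold *uniformly* in $k$ if the atlas and the constants do not depend on $k$.

**Theorem 2.4.** *Let $\Omega$ be nontrapping and let $m>0$. There are $A>0$, finitely many real semialgebraic functions $S_j$ on $\Gamma$, independent of $k$, and families $(a_{j,q})_{q\ge1}$, admissible uniformly in $k$, such that*
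$$\Big\|\phi-k^A\sum_je^{ikS_j}a_{j,q}\Big\|_{L^2(\Gamma)}\le C\big(k^Ae^{-q}+k^{-m}\big).\tag{2.2}$$
*Moreover, $e^{-Ak}\phi$ is tame uniformly in $k$.*

The proof is given in §5.

### 2.3 HNA approximation space

Add the phase $S_0=0$ to those of Theorem 2.4. Choose one atlas of $\Gamma$ serving for all the families in that theorem, as Lemma 3.3 permits. Its cells are our patches, and $(X_1,X_2)$ identifies each with the unit square. On the square, use the tensor product of the geometric mesh with $p$ layers at each end, defined in Appendix A.

Let $V_N$ consist of the functions $\sum_je^{ikS_j}P_j$, where each $P_j$ is, on each element, a polynomial of degree at most $p$ in each of $X_1,X_2$. Its dimension satisfies $N\le Cp^4$.

**Theorem 2.5.** *Let $\Omega$ be a nontrapping polyhedron, sound-soft or sound-hard, and let $m>0$. There are $C,A,\tau>0$ such that, for all $\mathbf d$, all $k\ge k_0$ and all $p\ge1$,*
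$$\inf_{v\in V_N}\|\phi-v\|_{L^2(\Gamma)}\le C\big(k^Ae^{-\tau p}+(k+p)^{-m}\big).$$
*In particular, $N=O(\log^4(2+k))$ gives error $O(k^{-m})$, and $N=O\big((\log(2+k)+\varepsilon^{-1/m})^4\big)$ gives error at most $\varepsilon$.*

*Proof.* Apply Lemma A.1 to the two statements of Theorem 2.4, with $q$ a small multiple of $p$. The error is bounded both by $C(k^Ae^{-\tau p}+k^{-m})$ and by $Ce^{Ak-\tau p}$. Use the first bound if $p\le2Ak/\tau$ and the second otherwise. ∎

By (2.1), for strictly star-shaped sound-soft polyhedra the Galerkin solution also attains any prescribed algebraic order in $k$ with $O(\log^4k)$ unknowns.

**Remark 2.6.** The patches and phases depend on $\Omega$, $m$ and $\mathbf d$. They come from cell decompositions rather than explicit formulae, and may include auxiliary phases in addition to those of the geometrical theory of diffraction. Their number is bounded uniformly in $\mathbf d$, but we do not estimate its growth with $m$. We do not address the cost of assembling the Galerkin system.

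## 3 Approximation properties of the wave kernel

In this section $\Omega$ may be trapping. Fix $R\ge1$ with $\overline\Omega\subset\{|x|<R/2\}$. Let $v_l(t)$ be the solution of the wave equation, with the given boundary condition, that equals $(t-\mathbf d\cdot x)_+^l/l!$ for $t\le-R$.

**Theorem 3.1.** *For each $T$ there is $l$ such that $v_l$ is tame on $(-R,T)\times B_R$.*

### 3.1 Operations on tame functions

We use the preparation theorem [17, 20] in Miller's semialgebraic form [19, Main Theorem]; see also [11, Proposition 4.4.2]. It states that the domain of a semialgebraic function $g(x,y)$, $y\in\mathbb R$, is a finite union of semialgebraic graphs and bands $\{x\in B,\ \alpha(x)<y<\beta(x)\}$, and that on each band
$$g=a(x)|y-\theta(x)|^{r}F(b(x,y)).$$
Here $\theta(x)\notin(\alpha(x),\beta(x))$, and $b$ is a bounded map with components $a_i(x)|y-\theta(x)|^{r_i}$. The functions $a,a_i,\theta$ are semialgebraic, the exponents are rational, and $F$ is analytic and nonzero near the closure of the range of $b$.

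Call a positive function $g$ on a cell *regular* if $\log g$ is holomorphic with bounded gradient on a tube. Then
$$|g(s+is')-g(s)|\le C|s'|\,g(s).\tag{3.1}$$
Regular functions are closed under products, real powers and, after narrowing the tube, sums.

**Lemma 3.2.** *Given finitely many semialgebraic functions on a bounded set, there is an atlas on each cell of which each function is zero or plus or minus a regular function.*

*Proof.* We use induction on the number of variables other than $\mathbf d$; if there are none, the functions are constants. Prepare each function in the last variable $y$ and refine to common bands. Apply the induction hypothesis to $1_B,\alpha,\beta,\beta-\alpha,\alpha-\theta,\beta-\theta,a,a_i$. In the last cell coordinate $s$,
$$|y-\theta|=\frac{|\alpha-\theta|+e^s|\beta-\theta|}{1+e^s},$$
which is regular. So the components of $b$ are bounded, and are zero or regular up to sign. By (3.1), $b$ maps a thin tube into a set on which $\log|F|$ is holomorphic with bounded gradient. ∎

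**Lemma 3.3.** *(i) Finitely many admissible families have a common atlas. Admissibility is preserved by sums, products, integration in some of the variables, and composition with semialgebraic maps under which null sets have null preimages.*

*(ii) If $g$ is a bounded semialgebraic map, and $F_q$ is holomorphic and $O(e^{Cq})$ on a fixed complex neighbourhood of the closure of its range, then $F_q(g)$ is admissible. So is $(W+e^{-q})^{-1}$ for semialgebraic $W>0$.*

*Proof.* For a composition with $\Phi$, apply Lemma 3.2 to $(x_i-\alpha_i)\circ\Phi$ and $(\beta_i-x_i)\circ\Phi$ for all the old cells. The old coordinates $s$ become holomorphic functions of the new ones, real at real points and with bounded gradient. They therefore map a thin tube into the old tube. Taking $\Phi$ to be the identity gives common atlases, and hence sums and products.

After a permutation we may integrate in the last variable. Each cell contributes $(\beta_n-\alpha_n)\int_0^1f_q\,dX_n$, which is admissible. Part (ii) follows from Lemma 3.2 and (3.1). ∎

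Consequently, tameness is preserved by linear or bilinear operations that are built from these and are bounded on $L^2$. Composition of kernels is an example.

For functions independent of $\mathbf d$, call $f$ *weakly tame* if $Wf$ is tame for some bounded semialgebraic $W$ that is positive almost everywhere. Weak tameness is preserved by multiplication by semialgebraic functions. It is also preserved by composition with semialgebraic maps that are submersions almost everywhere: piecewise, complete the map to a change of variables and absorb the Jacobian into $W$.

**Lemma 3.4.** *If $f(x,y)$ is weakly tame and $\int\|f(\cdot,y)\|_{L^a}^b\,dy<\infty$ for some $a>2$, $b>1$, then $\int f\,dy$ is tame. In particular, a weakly tame function in $L^a$ is tame.*

*Proof.* With $\epsilon=e^{-q}$, write $f=Wf/(W+\epsilon)+\epsilon f/(W+\epsilon)$. The first term is within $Ce^{-q}$ of an admissible family. By Łojasiewicz's inequality, $\{W<\epsilon\}$ has measure $O(\epsilon^c)$. So $\epsilon/(W+\epsilon)$ is bounded by a positive power of $\epsilon$ in every Lebesgue space with finite exponent. Minkowski's and Hölder's inequalities show that the second term contributes $O(\epsilon^c)$. ∎

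**Lemma 3.5.** *If $f(x,t)$ is tame, there are finitely many semialgebraic $S_j(x)$ and families $a_{j,q}$, admissible uniformly in $k>0$, such that*
$$\Big\|\int e^{ikt}f(x,t)\,dt-\sum_je^{ikS_j}a_{j,q}\Big\|_{L^2}\le Ce^{-q}.$$

*Proof.* Replace $f$ by $f_q$ and consider a cell $\alpha(x)<t<\beta(x)$. Put $L=\beta-\alpha$ and $t=\alpha+LX$. Since $f_q$ is bounded and holomorphic for $|\arg(X/(1-X))|<c$, we may integrate along the two segments joining $0$ and $1$ to $X_*=\frac12(1+i\tan(c/3))$. This gives
$$e^{ik\alpha}L\int_0^{X_*}e^{ikLX}f_q\,dX+e^{ik\beta}L\int_{X_*}^1e^{ikL(X-1)}f_q\,dX.$$
We may assume $L$ is regular, so $|\arg L|<c/3$ on a thin tube. There the exponentials under the integrals have modulus at most one. ∎

For a bounded angular variable $t$, such as a polar angle or a time on a link, we use the coordinate $\tan(t/L)$ with $L$ a large integer. Then $e^{it}$ and addition of angles are semialgebraic, while $t$ is an analytic function of the coordinate.

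### 3.2 Waves on cones

Let $\Delta$ be the Friedrichs Laplacian. Put $\nu=(-\Delta+\frac14)^{1/2}$ on surfaces of curvature one, and $\nu=(-\Delta)^{1/2}$ on the other spaces. The wave equation $(\partial_t^2+\nu^2)v=0$ has unit propagation speed. In dimension $n$, the Sobolev inequality gives
$$\sup_x\|1_{[0,\lambda]}(\nu)(x,\cdot)\|_{L^2}^2\le C\lambda^n\tag{3.2}$$
for $\lambda\ge1$, and for all $\lambda>0$ on a flat cone.

Consider the flat cone over a surface $Y$, with $n=3$ and $\operatorname{sn}\rho=\rho$, or the spherical cone over a circle $Y$, with $n=2$ and $\operatorname{sn}\rho=\sin\rho$. Here $\rho$ is the distance to the apex. Write $\mu$ for the operator $\nu$ of $Y$. For $\operatorname{Re}\zeta>0$, with $|\operatorname{Im}\zeta|<\pi$ if $n=2$, put respectively
$$w=\frac{\rho^2+\rho'^2+\zeta^2}{2\rho\rho'},\qquad w=\frac{\cosh\zeta-\cos\rho\cos\rho'}{\sin\rho\sin\rho'}.$$
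Then $2w=\eta+\eta^{-1}$, with $\eta$ in the unit disc slit along $(-1,0]$. The radial kernel of $\nu^{-1}e^{-\zeta\nu}$ is $\pi^{-1}(\operatorname{sn}\rho\operatorname{sn}\rho')^{(1-n)/2}Q_{\mu-1/2}(w)$, where
$$Q_{\mu-1/2}(w)=\eta^{1/2}\int_0^1\frac{(y\eta)^\mu\,dy}{\sqrt{y(1-y)(1-y\eta^2)}}.\tag{3.3}$$
For flat cones of any dimension this is the Cheeger–Taylor formula [9], [22, §8.8]. The spherical case follows by writing the Green's function of a wedge in two ways: as that of $\mathbb R$ times a plane cone, and as that of the flat cone over the spherical cone.

Letting $\zeta\to-it$ gives the radial kernel $(\operatorname{sn}\rho\operatorname{sn}\rho')^{(1-n)/2}G(w)$ of $\nu^{-1}\sin t\nu$, where
$$\sqrt2\,\pi G(w)=\int_0^\pi(\cos s-w)_+^{-1/2}\cos s\mu\,ds-\sin\pi\mu\int_0^\infty(-w-\cosh s)_+^{-1/2}e^{-s\mu}\,ds.\tag{3.4}$$
Behind the diffracted front $t=\rho+\rho'$ we have $w<-1$ and $G(w)=\pi^{-1}\cos(\pi\mu)\,Q_{\mu-1/2}(-w)$.

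### 3.3 Proof of Theorem 3.1

Put $C_0(t)=\cos t\nu$ and $C_{l+2}(t)=\int_0^t(t-t')C_l(t')\,dt'$, so that $C_2(t)=\nu^{-2}(1-\cos t\nu)$. Say that a space has property (P) if, for some $\tau_0>0$, the kernel of $C_2(t)$ is tame on bounded sets for $|t|<\tau_0$. Circles have (P), because the kernel is $\frac12(|t|-\operatorname{dist})_+$ for small $t$. We pass from circles to surfaces, and then to $M$.

*Step 1: long times.* If $v$ solves the wave equation and $\partial_t^2\tilde v=v$, then
$$\tilde v(t+s)+\tilde v(t-s)-2\tilde v(t)=2C_2(s)v(t).\tag{3.5}$$
Replace $t$ by $t-s$ and average over $\tau_0/4<s<\tau_0/2$. Under (P), if $v$ and $\tilde v$ are tame on a time interval of length at least $\tau_0$, then $\tilde v$ is tame for a further time $\tau_0/4$.

Take $v=v_l$ and $\tilde v=v_{l+2}$, which are explicit for $t\le-R$, and iterate. This shows that (P) for $M$ implies Theorem 3.1.

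Next take $v=C_0$ and integrate (3.5) $l$ times in $t$, with $l$ even. The same identity holds for $C_l$ and $C_{l+2}$, up to a polynomial in $t$ whose coefficients are multiples of $C_4(s),\dots,C_{l+2}(s)$. Thus (P) for a link implies that some $C_l$ is tame for $|t|<4$.

*Step 2: eigenfunctions.* Let $e_j$ be real orthonormal eigenfunctions of $\mu$ on a link $Y$, with eigenvalues $\mu_j$. We claim that those with $\mu_j\le Cq$ are uniformly admissible. This is clear on a circle.

On a surface, (3.2) and interior analytic regularity extend $e_j$ holomorphically, with bound $Ce^{Cq}$, to a complex ball about each point $\omega$. Its radius is a fixed multiple of the distance from $\omega$ to the cone points. Apply Lemma 3.2 to the Cartesian components of $\omega-P$ for every cone point $P$. By (3.1), a thin tube is mapped into these balls, which proves the claim.

*Step 3: complex times.* Suppose that $Y$ has (P). We show that the kernel of $\eta^\mu=e^{-z\mu}$ is weakly tame for $\eta$ in the slit disc, that is, for $\operatorname{Re}z>0$ and $|\operatorname{Im}z|<\pi$. For $\operatorname{Re}z\ge1$, truncate the eigenfunction expansion at $\mu_j\le Cq$ and use Step 2.

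For $\operatorname{Re}z<1$, apply Ewald's splitting to the Poisson integral:
$$e^{-z\mu}=\frac z\pi\int_{\mathbb R}\frac{e^{-q(t^2+z^2)}}{t^2+z^2}\cos t\mu\,dt+\frac z{\sqrt\pi}\int_0^qa^{-1/2}e^{-az^2-\mu^2/4a}\,da.$$
In the second term $|e^{-az^2}|\le e^{\pi^2q}$. So the eigenvalues $\mu_j>Cq$ contribute $O(e^{-q})$ in Hilbert–Schmidt norm if $C$ is large. The other $O(q^2)$ terms are admissible by Step 2 and Lemma 3.3(ii).

In the first term, write $\cos t\mu=\partial_t^lC_l(t)$ and integrate by parts. The range $|t|>4$ contributes $O(e^{-q})$. On $|t|<4$, the coefficient of $C_l(t)$ becomes admissible after multiplication by $(1-|\eta|)^{2l+2}$. Indeed, $(1-|\eta|)/(z\pm it)$ is an analytic function times the bounded semialgebraic function $(1-|\eta|)/(1-e^{-(z\pm it)/L})$. Since $C_l$ is tame by Step 1, the assertion follows.

*Step 4: cones.* On the cone over $Y$,
$$C_2(t)=\operatorname{Re}\int_0^{-it}\nu^{-1}e^{-\zeta\nu}\,d\zeta.$$
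Parametrise the path by $0<b<1$, taking
$$\zeta=t\big(b(1-b)-ib\big)\ \ (n=3),\qquad \tanh(\zeta/2)=\tan(t/2)\big(b(1-b)-ib\big)\ \ (n=2).$$
Then $\eta$ is semialgebraic, and $(t,b)\mapsto\eta$ is a submersion almost everywhere. By Step 3, the kernel of the integrand in (3.3) is weakly tame. By (3.2) it is bounded by $C(1-|\eta|)^{-5/2}(y(1-y))^{-1/2}$. Lemma 3.4 shows that $(1-|\eta|)^3Q_{\mu-1/2}(w)$ is tame. Hence the kernel of $\nu^{-1}e^{-\zeta\nu}\partial_b\zeta$ is weakly tame.

By (3.2), the kernel of $\nu^{-1}e^{-\zeta\nu}$ has local $L^2$ and $L^\infty$ norms $O((\operatorname{Re}\zeta)^{-1/2})$ and $O((\operatorname{Re}\zeta)^{-2})$. Its $L^{9/4}$ norm is therefore $O((\operatorname{Re}\zeta)^{-2/3})$. Since $\operatorname{Re}\zeta\ge ctb(1-b)$ and $|\partial_b\zeta|\le Ct$, Lemma 3.4 applies to the integral in $b$. So the cone has (P).

By finite propagation speed, a link or $M$ has (P) if all its local cones do. Steps 1–4 thus give (P) first for the two-dimensional links and then for $M$. ∎

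## 4 Decay of multiply diffracted waves

Put $U(t)=e^{-it\nu}$, and let $\psi,\psi_1,\psi_2$ denote functions in $C_c^\infty(0,\infty)$.

**Theorem 4.1.** *Let $\Omega$ be nontrapping. For all $R$ and $m$ there is $T$ such that*
$$\|1_{B_R}U(t)\psi(\nu/k)1_{B_R}\|=O(k^{-m}),$$
*uniformly for $t$ in bounded subsets of $[T,\infty)$.*

### 4.1 Approximate rays

Let $X$ be $M$ or a two-dimensional link, and let $\mathcal V$ be its set of vertices or cone points. *Negligible* means $O(k^{-\infty})$ in norm. A *wave* is a bounded family $v$ in $L^2(X)$ with $v-\psi(\nu/k)v$ negligible for some $\psi$. It is *localised* in a set if it is negligible outside that set. Fourier inversion gives
$$U(t)\psi(\nu/k)=k^2\int_{\mathbb R}h\big(k(t'-t)\big)\,\nu^{-1}\sin t'\nu\,dt',\qquad \hat h(\lambda)=-2i\lambda\psi(\lambda).\tag{4.1}$$
Here $h$ is a Schwartz function all of whose moments vanish. In particular, waves have unit propagation speed up to negligible errors.

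A *cutoff of scale* $r\ge k^{-1/3}$ is a function $0\le\chi\le1$ supported in a ball of radius $Cr$, with derivatives $O(r^{-|\alpha|})$. We require it to be constant within $cr$ of $\mathcal V$, and to depend only on the axial coordinate $z$ within $cr$ of an edge. Partitions of unity by such cutoffs exist.

Near an edge, the iterated commutators of $\chi$ with $\Delta$ and $D_z=-i\partial_z$ involve only $z$-derivatives. So each commutator with $\nu^2/k^2$ or $D_z/k$ gains a factor $(kr)^{-1}$. By the usual commutator argument, cutoffs map waves to waves, and enlarge their spectral localisation in $(\nu/k,D_z/k)$ by at most $k^{-1/3}$.

Put $\delta=k^{-1/36}$. A *$\delta$-ray* consists of a bounded number of unit-speed geodesic legs, with jumps in position of size $O(\delta)$ and the following junction conditions.

- On a link, either the velocity jumps by $O(\delta)$, or the junction is within $O(\delta)$ of $\mathcal V$.
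- In $M$, we project to $\overline D$ and count reflections as junctions. Either the velocity jumps by $O(\delta)$, or the junction is within $O(\delta)$ of a face, edge or vertex and the velocity component tangent to it jumps by $O(\delta)$.

**Lemma 4.2.** *Let $0=t_0<\dots<t_l\le T$, and let $\chi_j$ be cutoffs of scale at least $\delta$. The product*
$$\chi_lU(t_l-t_{l-1})\cdots\chi_1U(t_1)\chi_0\,\psi(\nu/k)$$
*is negligible unless some $\delta$-ray is within $O(\delta)$ of $\operatorname{supp}\chi_j$ at time $t_j$ for every $j$. The bounds on its number of legs and its jumps depend only on $X$, $T$ and $l$.*

*Proof.* Using cutoffs in position and frequency, decompose a wave $v$ into polynomially many pieces $Qv$, called beams.

- Within about $2\delta^2$ of $\mathcal V$, use *vertex beams*, localised within $O(\delta^2)$ of a point of $\mathcal V$.
- Elsewhere within about $2\delta^{11}$ of an edge, use *edge beams*, localised within $O(\delta^{11})$ of a point of the edge, with $D_z/\nu$ within $O(\delta^{11})$ of some $\kappa\in[-1,1]$.
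- Everywhere else, use *regular beams*, microlocalised within $O(\delta^{12})$ of a position and a direction.

We follow each beam along a leg, decompose it again, and repeat. By Duhamel's formula, its evolution may be computed in a model space as long as the model solution is localised where that space agrees with $X$.

*The legs.* A regular beam follows its geodesic with width $O(\delta^{12})$. This is Egorov's theorem on $\mathbb R^3$ or $S^2$ for symbols of scale $k^{-1/3}$ [25]. We stop when its centre reaches distance $\delta^{11}$ from an edge or $\delta^2$ from $\mathcal V$.

On a cone, a wave localised in $\rho\le b$, with $b\ge\delta^{11}$, is localised in $|\rho-t|\le3b$ at time $t$. The upper bound on $\rho$ is finite propagation speed. For the lower bound, (3.3) and Cauchy's estimates show that the $j$th time derivative of $G$ is $O(b^{-j-1})$ at distance $b$ behind the diffracted front, uniformly in $\mu$. The integral (4.1) is therefore negligible there. We follow a vertex beam for time $\delta$, taking any radial segment as its leg.

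For an edge beam, Fourier transformation in $z$ and nonstationary phase give $z=z_0+\kappa t+O(\delta^{11})$. A wedge is also a cone about each point of its edge. So the preceding paragraph shows that the squared distance from the edge is
$$(1-\kappa^2)t^2+O(\delta^{11}).\tag{4.2}$$
We stop when $(1-\kappa^2)t^2=\delta^{10}$, or when $z_0+\kappa t$ reaches distance $\delta^2$ from $\mathcal V$. The leg is any segment leaving the edge with axial velocity $\kappa$.

Every leg also ends at the next $t_j$, where we apply $\chi_j$. The localisation properties above give the junction conditions for each chain of non-negligible beams. Junctions not involving vertex beams have errors $O(\delta^5)$. It remains to bound the number of legs between successive $t_j$, since then only polynomially many negligible errors occur.

*The count.* We use the identity $\|Qv\|^2=\langle U(t)Q^*Qv,U(t)v\rangle$, in which $Q^*Qv$ is a beam at the same place as $Qv$. It shows that a piece is negligible if its evolution later separates from that of the whole wave.

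By (4.2), a piece leaving an edge is thus negligible if its geodesic in the wedge returns towards the edge to distance $\delta^5/2$. The other pieces must leave the region where the distance to that edge is less than $c\operatorname{dist}(\cdot,\mathcal V)$ before they meet an edge again. Hence a leg between two edge beams either has length at least $c$, or lies near a vertex and subtends an angle at least $c$ there.

Place that vertex at the origin, and consider $J$ consecutive legs near it with no vertex beam. Put $f=\gamma\cdot\gamma'$ and $I=|\gamma|^2-f^2$. On each leg $f'=1$ and $I$ is constant, and both jump by $O(\delta^5)$ at junctions. Also $|\gamma|\ge\delta^2/2$. Let $I_0$ be the larger of $\delta^4$ and the initial value of $I$. For fixed $J$ and large $k$, the angular speed satisfies
$$\frac{\sqrt I}{I+f^2}\le\frac{C\sqrt{I_0}}{I_0+(t-t_*)^2}$$
for some $t_*$, with $C$ independent of $J$. The total angle is at most $C\pi$, so $J$ is bounded.

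Now decompose a vertex beam at time $\delta$. If a piece has $f\le\delta/2$, then after a further time $\delta/2$ all its descendants have $|\gamma|^2\le\frac74\delta^2+O(\delta^3)$. The whole wave is then at $|x|=\frac32\delta+O(\delta^2)$, so the piece is negligible. For the other pieces $f$ stays positive, so they travel a distance at least $c$ before the next vertex beam. On a link, the same comparison discards pieces heading back to the cone point, and nothing more is needed.

Finally, a geodesic subtends an angle at most $\pi$ at an edge, vertex or cone point. Applying this first in the links and then in $M$ bounds the number of reflections on each leg. ∎

**Lemma 4.3.** *Let $r\ge\sqrt\delta$. The $\delta$-rays in $M$ of a given duration joining two given balls of radius $r$ lie, at each time, in a bounded number of balls of radius $Cr$.*

*Proof.* There are boundedly many possible sequences $L_1,\dots,L_J$ of planes, lines and points spanned by the strata at the junctions. For a junction in free space take $L_j=\mathbb R^3$. Fix one sequence. Following [4], glue $J+1$ copies of $\mathbb R^3$ in a chain along the $L_j$. The resulting space is CAT(0) [3, II.11.1]. A projected $\delta$-ray of duration $T$ lifts to a path of length $T+O(\delta)$ in it.

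Let $\xi_0,\dots,\xi_J$ be its velocities. A competing path with the same ends $y_0,y_{J+1}$ and bounded intermediate points $y_j\in L_j$ has length at least
$$\sum_j\xi_j\cdot(y_{j+1}-y_j)=\xi_J\cdot y_{J+1}-\xi_0\cdot y_0-\sum_{j=1}^J(\xi_j-\xi_{j-1})\cdot y_j.$$
By the junction conditions, this expression is independent of the intermediate points up to $O(\delta)$. So it equals $T+O(\delta)$.

CAT(0) comparison now puts the lifted ray within $O(\sqrt\delta)$ of the geodesic joining its ends. Two geodesics whose ends are within $2r$ stay within $2r$. Project back to $\mathbb R^3$, and note that each point has at most two lifts to $M$. ∎

### 4.2 Non-geometric diffraction

**Proposition 4.4.** *Let $x,x'\in X$ and $t_0>0$, with $t_0=\pi$ if $X$ is a link. Suppose that no geometric ray of length $t_0$ joins $x$ to $x'$. Let $r=k^{-\vartheta}$ with $0<\vartheta\le1/100$. There is $c>0$ such that*
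$$\|1_{B'}U(t)\psi(\nu/k)1_B\|\le Ck^{-c}\tag{4.3}$$
*whenever $|t-t_0|<c$ and $B,B'$ are balls of radius $r$ centred within $c$ of $x,x'$.*

*Proof. Step 1: reduction to one diffraction.* Consider the limits, as $\delta\to0$, of $\delta$-rays whose ends and durations tend to $x,x',t_0$. They satisfy the junction conditions exactly. After trivial junctions are deleted, the count in Lemma 4.2 bounds their number of legs in terms of $t_0$. None is geometric, so each violates Definition 2.1 at some interior time.

There are only finitely many such limits $\gamma_i$. In $M$, the proof of Lemma 4.3 gives at most one projected path for each sequence $(L_j)$, and it has finitely many lifts. On a link, the violation occurs at a cone point. All arcs between $x$, cone points and $x'$ are therefore shorter than $\pi$. Each is determined by its ends and the sequence of sides it crosses.

On a link, the conclusion of Lemma 4.3 holds for $\delta$-rays close to some $\gamma_i$. Such a ray passes within $\sqrt\delta$ of the cone point of the violation, since otherwise its limit would be geometric there. Cut it at that passage and at the junctions near cone points. Each piece has length at most $\pi-c$ and, after one of boundedly many unfoldings, is within $O(\sqrt\delta)$ of a great circle arc. Such arcs are Lipschitz functions of their ends.

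Choose a time $t_i$ of violation for each $\gamma_i$, and put $a_i=\gamma_i(t_i)$. Choose $s_0$ so small that the intervals $[t_i-s_0,t_i+s_0]$ are equal or disjoint and lie in $(0,t_0)$. We also require that $\gamma_i$ be radial on both halves and that the ball $B(a_i,4s_0)$ be conical.

Insert partitions of unity of scale $r$ at the times $0$, $t_i\pm s_0$ and $t$. By Lemmas 4.2 and 4.3, only boundedly many of the resulting products are non-negligible. If $c$ is small and $k$ large, each follows a $\delta$-ray close to some $\gamma_i$. It thus contains a factor $\chi'U(2s_0)\chi$ with cutoffs near $\gamma_i(t_i\pm s_0)$.

It therefore suffices to prove (4.3) on an exact cone over $Y$, with
$$x=(s_0,\omega),\qquad x'=(s_0,\omega'),\qquad t_0=2s_0,$$
where no geometric ray of length $\pi$ joins $\omega$ to $\omega'$ in $Y$. In this configuration the variable $w$ of (3.4) is close to $-1$.

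*Step 2: $X$ is a link.* Now $Y$ is a circle, on which $\cos s\mu$ averages the translations by $\pm s$. By hypothesis only values $s\le\pi-c$ contribute to the first term of (3.4), so that term is smooth. The kernel of $\sin(\pi\mu)e^{-s\mu}$ is the periodisation of
$$\frac1{2\pi}\sum_\pm\frac{\pi\pm\theta}{(\pi\pm\theta)^2+s^2}.$$
At the angles concerned it is smooth in $s^2$. The second term of (3.4) is thus smooth up to $w=-1$, where it has a bounded jump. By (4.1), the kernel in (4.3) is bounded by $Ck(1+k|t-\rho-\rho'|)^{-2}$, up to a negligible term. Schur's test on $B'\times B$ gives the bound $Cr$. This proves the proposition for links.

*Step 3: $X=M$.* Enclose $B,B'$ in products of radial intervals and angular balls of size $Cr$. Between the radial intervals, the operator is a function $\mathcal T(\mu)$ whose values are operators in the radial variable. Unitarity of the Hankel transform gives $\|\mathcal T(\mu)\|\le C$ for all $\mu\ge0$.

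By (3.2), the frequencies $\mu\le2r^{-1/2}$ contribute $O(r^{1/2})$. Those with $\mu\ge k^2/2$ contribute $O(1/k)$, because $\nu^2\ge(\mu^2-\frac14)/\rho^2$. There remain $O(\log k)$ dyadic pieces $\mathcal T(\mu)\psi_1(\mu/\lambda)$ with $r^{-1/2}\le\lambda\le k^2$.

Let $w_0$ be the value of $w$ at time $t$ and the centres of the balls. Define $\beta$ by $\cos\beta=\max(w_0,-1)$, so that $\beta$ is close to $\pi$. By (3.4) and (4.1), up to a negligible term,
$$\mathcal T(\mu)=\int_0^\pi a(s)\cos s\mu\,ds+\sin\pi\mu\int_0^Cb(s)e^{-s\mu}\,ds,$$
with $a,b$ polynomially bounded in $k$. Since the moments of $h$ vanish, $a(s)$ is negligible unless $|\cos s-w_0|\le Cr$, which forces $|s-\beta|\le C\sqrt r$. Likewise $b$ is negligible unless $\beta=\pi+O(\sqrt r)$. The $j$th derivative of $\psi_1(\mu/\lambda)e^{-s\mu}$ in $\mu$ is $O(\lambda^{-j})$.

Hence the Fourier transform in $\mu$ of the dyadic piece is negligible outside $|s\mp\beta|\le Cr^{1/4}$. Separate these two intervals by convolution with $L^1$-bounded kernels, and take $\psi_2=1$ on $\operatorname{supp}\psi_1$. Up to a negligible term,
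$$\mathcal T(\mu)\psi_1(\mu/\lambda)=\sum_\pm F_\pm(\mu)\,\psi_2(\mu/\lambda)e^{\pm i\beta\mu}.$$
Here each $F_\pm$ is bounded, includes a second factor $\psi_2(\mu/\lambda)$, and has Fourier transform negligible outside $|s|\le Cr^{1/4}$.

The even extension of $F_\pm$ has the same Fourier localisation. By finite propagation speed on $Y$, the operator $F_\pm(\mu)$ moves angular supports by at most $Cr^{1/4}\le\lambda^{-\vartheta/9}$, up to negligible errors. Apply the proposition for links to $\psi_2(\mu/\lambda)e^{-i\beta\mu}$ and its complex conjugate, with exponent $\vartheta/9$. Each dyadic piece contributes $O(\lambda^{-c})=O(r^{c/2})$, and summing proves (4.3). ∎

### 4.3 Proof of Theorem 4.1

We may assume that $\overline\Omega\subset\{|x|<R/2\}$. Take $r=k^{-1/100}$, and let $T_0$ be the nontrapping time for $B_{R+3}$. By compactness, (4.3) holds at $t=T_0$, with one constant $c$, for all pairs of balls of radius $r$ in $B_{R+2}$.

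For $t>nT_0$, insert partitions of unity of scale $r$ at the times $0,T_0,\dots,nT_0,t$. Away from $\Omega$ a $\delta$-ray is straight up to $O(\delta)$, so one with both ends near $B_R$ stays in $B_{R+1}$. There are $O(r^{-6})$ choices of the first and last cutoffs. By Lemmas 4.2 and 4.3, each admits only boundedly many non-negligible choices of the others. Each resulting product has norm $O(k^{-cn})$.

The total is $O(k^{6/100-cn})$. Since $c$ is independent of $n$, we may choose $n$ so that this is $O(k^{-m})$. ∎

## 5 Proof of Theorem 2.4

Let $\Theta(t)$ equal $0$ for $t\le0$, $1$ for $t\ge1$, and $\big(1+e^{1/t-1/(1-t)}\big)^{-1}$ in between. It is smooth. In the cell coordinate of $(0,1)$ it equals $(1+e^{-2\sinh s})^{-1}$, so it and its derivatives are admissible.

Put $f(t)=\Theta(t)e^{-ikt}$. Let $u_{\rm on}$ be the solution of the wave equation, with the given boundary condition, that equals $f(t-\mathbf d\cdot x)$ for $t\le-R$. The next lemma uses a cutoff construction in the style of Vainberg [23].

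**Lemma 5.1.** *For each $m'$ there is $T$ such that $\|u-e^{ikT}u_{\rm on}(T)\|_{L^2(B_R)}\le Ck^{-m'}$. Also $\|u\|_{L^2(B_R)}\le Ck$.*

*Proof.* Bounded ranges of $k$ are covered by well-posedness, so let $k$ be large. Put $Z=ue^{-ikt}-u_{\rm on}$ and $K=1+\|u\|_{L^2(B_R)}$. Choose smooth $\chi,\chi_1$, supported in $\{|x|<R\}$ and equal to one near $\overline\Omega$, with $\chi=1$ on $\operatorname{supp}\chi_1$. Choose a smooth $\theta(t)$ equal to $1$ for $t\le-R$ and $0$ for $t\ge0$.

The function $F=-(\Delta+k^2)((1-\chi)u^s)$ is supported in $\{|x|<R\}$ and has norm $O(kK)$. Let $V$ be the retarded free wave with source $\theta(t)Fe^{-ikt}$. It equals $(1-\chi)u^se^{-ikt}$ for $t\le-R$. By Huygens' principle it vanishes in $\{|x|<R\}$ for $t\ge2R$. Hence
$$Z_0=(1-\chi)\big(1-\Theta(t-\mathbf d\cdot x)\big)u^ie^{-ikt}+(1-\chi_1)V+\theta\chi ue^{-ikt}$$
equals $Z$ for $t\le-R$ and vanishes in $B_R$ for $t\ge2R$.

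Moreover, $(\partial_t^2-\Delta)Z_0=e^{-ikt}S$, where $S$ is supported in $[-R,2R]\times B_R$ and $\|\partial_t^jS\|_{L^2}\le C_jk^2K$. For $T>2R$, Duhamel's formula gives, on $B_R$,
$$Z(T)=-\int\nu^{-1}\sin\big((T-t)\nu\big)\,e^{-ikt}S(t)\,dt.$$
The spectral range $|\nu-k|\ge k/2$ contributes $O(k^{-\infty}K)$, by integration by parts in $t$. By Theorem 4.1, the rest is $O(k^{-m'-1}K)$ in $L^2(B_R)$ if $T$ is large. Energy estimates and finite propagation speed give $\|u_{\rm on}(T)\|_{L^2(B_R)}\le Ck$. Absorbing the error gives $K\le Ck$, and the lemma follows. ∎

*Boundary values.* For some $a>2$,
$$\|\phi\|_{L^a(\Gamma)}\le Ck^3.\tag{5.1}$$
In the sound-hard case this follows from the $H^1$ trace theorem. In the sound-soft case we use the fact that, on a Lipschitz polyhedron, an $H^1_0$ function with Laplacian in $L^2$ lies in $H^{3/2+\epsilon}$ for some $\epsilon>0$ [12].

Let $b$ be a compactly supported semialgebraic function on $\mathbb R^3$, equal to $|y|$ near $0$ and of class $C^6$ elsewhere. Then $\Delta^2b=b_1-8\pi\delta_0$ with $b_1\in C^1$. Since $\Delta^2u=k^4u$, we have $8\pi u=(b_1-k^4b)*u$ wherever $M$ is Euclidean on the support of the convolution.

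Rescale $b$ to a ball of radius $c\operatorname{dist}(x,\Sigma)$ about $x\in\Gamma$, and differentiate in the sound-soft case. With $W=\operatorname{dist}(x,\Sigma)^4$, this gives
$$W(x)\phi(x)=\int_{B_R}\big(k^4K_1(x,y)+K_2(x,y)\big)u(y)\,dy,\tag{5.2}$$
where $K_1,K_2$ are bounded, semialgebraic and independent of $k$.

*Proof of (2.2).* By (5.1) and the argument of Lemma 3.4, we can choose $L$ so that
$$\big\|\phi-W\phi/(W+k^{-L})\big\|_{L^2(\Gamma)}\le Ck^{-m}.$$
Take $T$ from Lemma 5.1 with $m'=m+L+4$, and then $l$ from Theorem 3.1. By Taylor's formula and linearity, on $B_R$,
$$u_{\rm on}(T)=\int_{-R}^Tf^{(l+1)}(T-t)\,v_l(t)\,dt.$$
Here $f^{(l+1)}(T-t)$ is $k^{l+1}e^{ik(t-T)}$ times a function of $t$ that is admissible uniformly in $k$. Substitution in (5.2) gives
$$W\phi=k^{l+5}\int_{-R}^Te^{ikt}g(\cdot,t)\,dt+O(k^{-m-L})\quad\text{in }L^2(\Gamma),$$
with $g$ tame uniformly in $k$. Apply Lemma 3.5 and divide by $W+k^{-L}$. On an atlas where $W$ is regular, $(W+k^{-L})^{-1}$ is holomorphic and $O(k^L)$ on a fixed tube. This proves (2.2) for any $A\ge l+5+L$.

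*Tameness of $e^{-Ak}\phi$.* In a conical ball of $M$, rescaled to radius one, separation of variables gives
$$u=\sum_jc_j\,\rho^{\mu_j-1/2}h_{\mu_j}(k\rho)\,e_j(\omega),\qquad h_\mu(z)=\Gamma(\mu+1)(2/z)^\mu J_\mu(z).$$
We have $|h_\mu(z)|\le e^{|z|}$. The product formula for $J_\mu$ gives $h_\mu(x)\ge e^{-x}$ for $0\le x\le\mu/2$. Integrating over $\rho\le\min(1,\mu_j/2k)$ and using Lemma 5.1 therefore gives $|c_j|\le Ce^{Ck}(1+\mu_j)$.

On $\rho\le\frac12$, truncation at $\mu_j\le Cq$ has error $O(e^{Ck-q})$. By Step 2 of §3.3, the retained sum is $e^{Ck}$ times an admissible family. Finitely many such half-balls cover $B_R$, and $R$ in Lemma 5.1 is arbitrary. So $e^{-Ck}u$ is tame on $B_R$, uniformly in $k$. By (5.2), (5.1) and the argument of Lemma 3.4, so is $e^{-Ak}\phi$ for $A$ large. ∎

## Appendix A. Geometric meshes and polynomial approximation

Fix a grading parameter $0<\sigma<1$. The geometric mesh on $[0,1]$ with $p$ layers at each end has the nodes $0$, $1$, $\sigma^j/2$ and $1-\sigma^j/2$, for $0\le j<p$.

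**Lemma A.1.** *Let $(f_q)$ be admissible on a two-dimensional cell. There is a piecewise polynomial $P$ on the tensor product mesh, of degree at most $p$ in each variable, such that $\|f_q-P\|_{L^2}\le Ce^{Cq-cp}$.*

*Proof.* In the coordinates $X_i$, the tube is a product of lenses $|\arg(X_i/(1-X_i))|<c$. Each mesh interval not touching $0$ or $1$ has a Bernstein ellipse inside the lens, with parameter greater than one and depending only on $\sigma$ and $c$. On products of such intervals, truncating the Chebyshev series gives a uniform error $Ce^{Cq-cp}$.

On the remaining elements take $P=0$. Their total area is $O(\sigma^p)$, because the Jacobian $(\beta_1-\alpha_1)(\beta_2-\alpha_2)$ is bounded. They therefore contribute at most $Ce^{Cq}\sigma^{p/2}$. ∎
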